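\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Random greedy triangle-packing:\\ the limit law of the final number of edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
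Random greedy triangle-packing starts from the complete graph on $n$ vertices and deletes the edges of a uniformly chosen triangle for as long as one exists. Bohman, Frieze and Lubetzky showed that the number of surviving edges is typically at most $n^{5/3+o(1)}$, and later that it is $n^{3/2+o(1)}$. Recent work of OpenAI and of Keevash sharpened this to $(1+o(1))n^{3/2}/(2\sqrt2)$.

Here we determine the limit law. The number of surviving edges satisfies a central and a local limit theorem, with centering $n^{3/2}/(2\sqrt2)-4n/15$ and variance asymptotic to $3n^{3/2}/(10\sqrt2)$. The proof solves, to every order in $n^{-1/2}$ and up to the last step of the process, the linear equations that govern the survival probabilities of subgraphs. It uses no earlier estimate on the process.
\end{abstract}

\section{Introduction}

Let $G(0)=K_n$, and obtain $G(i+1)$ from $G(i)$ by deleting the three edges of a uniformly random triangle of $G(i)$. After some number $M$ of steps the graph is triangle-free, and the deleted triangles form a maximal partial Steiner triple system. We study the number
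\[ X=|E(M)|=\tbinom n2-3M \]
of edges in the final graph $G(M)$.

Bollob\'as and Erd\H{o}s conjectured in 1990 that $\E X$ has order $n^{3/2}$ (see~\cite{BFL15}). Spencer~\cite{Spencer} and R\"odl and Thoma~\cite{RT} proved that $X=o(n^2)$ with high probability (w.h.p.), that is, with probability tending to $1$. Grable~\cite{Grable} obtained the exponent $11/6$ and outlined an argument for $7/4$. Using self-correcting martingale estimates, Bohman, Frieze and Lubetzky gave a short proof of the exponent $7/4$ in~\cite{BFL10}, reached $X=O(n^{5/3}\log^4n)$ in~\cite{BFL11}, and finally proved $X=n^{3/2+o(1)}$ in~\cite{BFL15}. Joos and K\"uhn~\cite{JK} found the exponent for the removal of any strictly $k$-balanced $k$-graph and conjectured the leading constant. In 2026, OpenAI~\cite{OpenAI} and Keevash~\cite{Keevash} proved that
\begin{equation}\label{eq:known}
X/n^{3/2}\longrightarrow \frac1{2\sqrt2}\qquad\text{in }L^2,
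\end{equation}
and Keevash obtained the analogous result for all strictly $k$-balanced $k$-graphs.

Both proofs of \eqref{eq:known} freeze the process at an edge density slightly above $n^{-1/2}$, where co-degrees are known up to a relative error $n^{-c}$ with $c$ small, and compare the remaining evolution with a process on a tree. Locating the distribution of $X$ takes much more precision. Its standard deviation turns out to be of order $n^{3/4}$, so the mean is needed to relative accuracy $o(n^{-3/4})$. At that accuracy the tree prediction is wrong. When the density is of order $n^{-1/2}$ the graph contains order $n$ wheels of each fixed length, and the triangles of a wheel form a cycle which the tree does not see. These wheels shift the mean by many standard deviations.

Our main result gives the shift, the variance and the limit law. We write $\tO(\cdot)$ for a bound that holds up to a constant power of $\log n$, and $\varphi$ for the standard normal density.

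\begin{maintheorem}\label{thm:main}
Let $X$ be the final number of edges in random greedy triangle-packing on $n$ vertices, and put
\[ \mu_n=\frac{n^{3/2}}{2\sqrt2}-\frac{4n}{15},\qquad \sigma_n^2=\frac{3\,n^{3/2}}{10\sqrt2}\,. \]
\begin{enumerate}
\item[(a)] $\E X=\mu_n+\tO(n^{1/2})$ and $\Var X=\sigma_n^2+\tO(n)$.
\item[(b)] $(X-\mu_n)/\sigma_n$ converges to a standard normal variable, in distribution and with all moments.
\item[(c)] Uniformly over integers $m\equiv\binom n2\pmod 3$,
\[ \Pr(X=m)=\frac3{\sigma_n}\,\varphi\Big(\frac{m-\mu_n}{\sigma_n}\Big)+o(n^{-3/4})\,. \]
\end{enumerate}
\end{maintheorem}

In particular, for $\omega=\omega(n)>0$, the statement $|X-\mu_n|\le\omega n^{3/4}$ holds w.h.p.\ if and only if $\omega\to\infty$. The proof also describes the final graph itself.

\begin{maintheorem}\label{thm:sub}
Uniformly over triangle-free graphs $F\subset K_n$ with $e(F)\le\exp((\log n)^{3/4})$ edges,
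\[ \Pr\big(F\subset G(M)\big)=\big(1+O(n^{-1/70})\big)(2n)^{-e(F)/2}\,. \]
\end{maintheorem}

We work with the probabilities that given subgraphs survive. These satisfy an exact but unclosed system of linear differential equations, and the main task is to show that the system can be truncated with an error smaller than any power of $n$. We do this by alternating two arguments. A crude probabilistic one turns strong estimates at one time into weak estimates over a following interval. The equations then turn the weak estimates back into strong ones, for a slightly smaller family of subgraphs.

Several ingredients have precedents. Hierarchies of this type are classical in random sequential adsorption~\cite{Evans}. Controlling a hierarchy through alternating sums, and expanding it in the inverse size of the system, is familiar from mean-field particle systems~\cite{PPS,PP,HR}. The self-correction in Lemma~\ref{lem:matrix} is a counterpart of that in~\cite{BFL11,BFL15} and of the linear stability bounds in~\cite{OpenAI,Keevash}. The tree recursion in Section~\ref{sec:good} goes back to Spencer~\cite{Spencer}, and Wolfovitz~\cite{Wolf} combined Spencer's method with semi-random rounds for the triangle-free process. Bounding the failure of a tree approximation by counting paths that lead to an extra edge also appears in~\cite{OpenAI,Keevash}. The passage from (b) to (c) follows the idea of Davis and McDonald~\cite{DM}.

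Section~\ref{sec:est} sets up the equations, states the central estimate, Theorem~\ref{thm:est}, and deduces Theorem~\ref{thm:sub}. We derive Theorem~\ref{thm:main} from this estimate in Section~\ref{sec:main} and prove the estimate in Section~\ref{sec:proof}.

\section{Correlation Estimates}\label{sec:est}

Throughout, $n$ is large. For a graph $F$ let $v(F)$, $e(F)$ and $\tau(F)$ be its numbers of vertices, edges and triangles, and put $|F|=v(F)+e(F)$. For $f\in E(F)$, let $F^f$ be $F$ together with a new vertex joined to both ends of $f$. The triangle formed by an edge $f$ and a vertex $w$ is denoted $f+w$, and $(n)_k$ is the falling factorial.

Give the triangles of $K_n$ independent uniform labels in $[0,1]$. Scan them in increasing order and delete the edges of each triangle that is intact when it is reached. Let $G_t$ be the graph left once the labels up to $t$ have been scanned. Given the history up to time $t$, the triangles of $G_t$ have independent uniform labels in $(t,1]$. Hence $G_1$ has the law of $G(M)$, and for every $F\subset K_n$
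\begin{equation}\label{eq:raw}
(1-t)\,\partial_t\Pr(F\subset G_t)=-\sum_T\Pr(F\cup T\subset G_t)\,,
\end{equation}
where $T$ ranges over the triangles of $K_n$ that share an edge with $F$. Put
\[ \eps=n^{-1/2},\qquad r=\sqrt{1/n+2t},\qquad p=\eps/r=(1+2nt)^{-1/2},\qquad s=-\log p\,. \]
Any one of $t,r,s$ may serve as the time variable. We have $0\le s\le\log n$ and $\partial_s=r\partial_r=r^2\partial_t$. Define $u=u_t$ by
\begin{equation}\label{eq:u}
\Pr(F\subset G_t)=p^{e(F)}(1-t)^{\tau(F)}u_t(F)\,.
\end{equation}
Then $p^{e(F)}u_t(F)$ is the probability that $F$ survives to time $t$ in the scan that skips the triangles of $F$. This defines $u_1$ as well, and shows that $p^{e(F)}u_t(F)$ is non-increasing in $t$.

A \emph{graph function} is a real function of graphs that is invariant under isomorphism and under adding isolated vertices. We regard $u_t$ as one; its values on graphs that do not fit in $K_n$ will not matter. For a triangle $T$ on $V(F)$ that is not contained in $F$, let $c(F,T)=\tau(F\cup T)-\tau(F)-1\ge0$. Define
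\begin{align*}
\cL g(F)&=\sum_{f\in E(F)}\big(g(F^f)-g(F)\big)\,,\\
\cS_1g(F)&=\sum_{T:\,|E(T)\cap E(F)|=2}(1-t)^{c(F,T)}g(F\cup T)\,,\\
\cS_2g(F)&=\sum_{T:\,|E(T)\cap E(F)|=1}(1-t)^{c(F,T)}g(F\cup T)-v(F)\sum_{f\in E(F)}g(F^f)\,,
\end{align*}
where now $T$ ranges over triangles on $V(F)$. These operators map graph functions to graph functions, since an isolated vertex contributes equally to the two terms of $\cS_2$. Substitute \eqref{eq:u} into \eqref{eq:raw}. The triangles of $F$ cancel the derivative of $(1-t)^{\tau(F)}$, each edge of $F$ lies in $n-v(F)$ triangles with a vertex outside $F$, and we obtain
\begin{equation}\label{eq:hier}
\partial_su=\cA u,\qquad \cA=-\cL-\eps r\cS_1-\eps^2\cS_2,\qquad u_0\equiv1\,.
\end{equation}

Since $\cL$ annihilates constants, \eqref{eq:hier} suggests that $u\approx1$. However, the equation for $F$ involves larger graphs, and estimating its terms in absolute value loses powers of $n$. We therefore track the differences
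\[ \nabla_Jg(F)=\sum_{S\subset J}(-1)^{|S|}g(F-S),\qquad J\subset V(F)\,. \]
Call $(F,J)$, taken up to isomorphism, a \emph{state} if any two non-adjacent vertices of $F$ have at most two common neighbors in $J$. Its \emph{level} is
\[ \ell(F,J)=3|J|-\#\{\text{edges of $F$ that meet $J$}\}\,. \]
Write $\nabla g$ for the vector $(\nabla_Jg(F))$ indexed by states. A \emph{transition} of a matrix indexed by states is a non-zero entry, viewed as a move from its row to its column.

\begin{lemma}\label{lem:matrix}
There are matrices $\Pi,R_0,R_1,R_2$ such that every graph function $g$ satisfies
\[ \nabla\cA g=(-\Pi+R)\nabla g,\qquad R=R_0+\eps R_1+\eps^2R_2\,, \]
and the following hold in row $(F,J)$.
\begin{enumerate}
\item[(i)] $\Pi$ is diagonal, and its entry is the number of vertices of degree one in $J$.
\item[(ii)] $R_0$ has constant entries with absolute sum at most $3|F|$. Its transitions raise the level by at least $1$.
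\item[(iii)] The entries of $R_1,R_2$ are polynomials in $r,t$ that do not otherwise depend on $n$, with absolute sum $O(|F|^3)$ for $t\in[0,1]$ and $0\le r\le2$. Each transition lowers the level by at most $21$. It removes at most $7$ vertices from $J$, possibly deleting some of them from $F$, and then applies an operation $F\mapsto F\cup T$ or $F\mapsto F^f$ that creates no edge at the remaining vertices of $J$.
\item[(iv)] Every transition increases $|F|$ by at most $3$ and $|J|$ by at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be the new vertex of $F^{ab}$. The edge $ab$ is present in $F-S$ exactly when $S$ avoids $a$ and $b$, so
\[ \nabla_J\cL g(F)=\sum_{ab\in E(F)}\nabla_{(J\setminus\{a,b\})\cup\{w\}}\,g(F^{ab})
=\sum_{ab\in E(F)}\ \sum_{Z\subset J\cap\{a,b\}}\nabla_{(J\setminus Z)\cup\{w\}}\,g(F^{ab}-Z)\,. \]
The pairs on the far right are states, because $w$ has degree at most two and its neighbors form a clique. If $Z=\emptyset$ the level rises by $1$. If $Z=\{a,b\}$ then $w$ is isolated and the term vanishes. If $Z=\{a\}$ the level rises by $\deg_F(a)-1$, and when $\deg_F(a)=1$ the new state is isomorphic to $(F,J)$. These last terms make up $\Pi$, and the other non-vanishing terms make up $-R_0$.

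Next consider the summand of $\cS_1$ or $\cS_2$ that belongs to a triangle $T$. Let $Z$ consist of the vertices of $J$ that lie in $T$ or are common neighbors of the ends of an edge in $E(T)\setminus E(F)$. Since $(F,J)$ is a state, $|Z|\le3+2\cdot2=7$. For $S\subset J$, both the presence of this summand for the graph $F-S$ and the exponent $c(F-S,T)$ depend only on $S\cap Z$. Applying $\nabla_J$ thus gives at most $2^7$ terms
\[ \pm(1-t)^{c(F-S,T)}\,\nabla_{J\setminus Z}\,g\big((F-S)\cup T\big),\qquad S\subset Z\setminus V(T)\,. \]
Treat the last term of $\cS_2$ in the same way, as a sum over a vertex and an edge $f$, with $Z$ the part of $J$ among these at most three vertices. No new edge meets $J\setminus Z$. So the new pairs are states, and the level drops by at most $3|Z|\le21$.
\end{proof}

Set $\Lambda=n^{1/50}$ and $\eta=n^{-1/60}$. For a vector $V$ indexed by states define
\[ \|V\|_K=\max_{|F|\le K}\Lambda^{\ell(F,J)}|V(F,J)|\,. \]
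By Lemma~\ref{lem:matrix}, whenever $|F|\le n^{o(1)}$,
\begin{equation}\label{eq:R}
\sum_{(F',J')}\big|R\big((F,J),(F',J')\big)\big|\,\Lambda^{\ell(F,J)-\ell(F',J')}\le \frac{3|F|}\Lambda+O\big(|F|^3\eps\Lambda^{21}\big)\le\eta\,.
\end{equation}
The vector $U=\nabla u$ solves $\partial_sU=(-\Pi+R)U$, with $U(F,J)=\one_{\{J=\emptyset\}}$ at time $0$. If this system were closed on small states, then \eqref{eq:R} and $\Pi\ge0$ would keep the norm of $U$ close to $1$. Our central estimate says that this conclusion is correct.

\begin{theorem}\label{thm:est}
For large $n$, all $t\in[0,1]$ and all states $(F,J)$ with $|F|\le\exp((\log n)^{4/5})$,
\[ |\nabla_Ju_t(F)|\le2\Lambda^{-\ell(F,J)}\,. \]
\end{theorem}

To obtain Theorem~\ref{thm:sub}, discard the isolated vertices of $F$ and note that $\partial_su(F)=(RU)(F,\emptyset)$. By \eqref{eq:R} and Theorem~\ref{thm:est} this is at most $2\eta$ in absolute value. Hence $|u_1(F)-1|\le2\eta\log n$, and the claim follows from \eqref{eq:u} at $t=1$.

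\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section all graphs $F$ are fixed, and implied constants and powers of $\log n$ may depend on them and on any other fixed integers.

\subsection{Expansion in powers of $n^{-1/2}$ ($u^{(a)}$)}

It is useful to allow a random initial graph. For $1/n\le\theta\le1$, start the scan from $G_{n,\lambda}$ with $\lambda=(n\theta)^{-1/2}$, and put
\[ r=\sqrt{\theta+2t},\qquad p=\eps/r,\qquad s=\log(r/\sqrt\theta)\,. \]
Then \eqref{eq:raw}--\eqref{eq:hier} and Lemma~\ref{lem:matrix} hold unchanged. Our process is the case $\theta=1/n$, and Theorem~\ref{thm:est} is used only in that case.

\begin{lemma}\label{lem:exp}
There are functions $u^{(a)}(F)$ of $t\in[0,1]$ and $\theta\in(0,1]$, for $a\ge0$, which do not depend on $n$, are analytic in $t$, and have the following properties.
\begin{enumerate}
\item[(i)] $u^{(0)}=1$ and $u^{(a)}(F)=O\big((1+s)^{22a}\big)$.
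\item[(ii)] For $\theta=1/n$ and every fixed $A$, uniformly in $t$, we have $u_t(F)=\sum_{a<A}\eps^au^{(a)}(F)+\tO(\eps^A)$.
\item[(iii)] For fixed $\theta$ and $j$ and all large $n$, the Taylor coefficients at $t=0$ satisfy $[t^j]u(F)=\sum_a\eps^a[t^j]u^{(a)}(F)$, and the terms with $a>2j$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Iterating Duhamel's formula $N$ times gives
\begin{align*}
U(s)={}&\sum_{m<N}\int e^{-(s-s_1)\Pi}R(s_1)e^{-(s_1-s_2)\Pi}\cdots R(s_m)e^{-s_m\Pi}\,U(0)\\
&+\int e^{-(s-s_1)\Pi}R(s_1)e^{-(s_1-s_2)\Pi}\cdots R(s_N)\,U(s_N)\,,
\end{align*}
with integrals over $s>s_1>s_2>\dots>0$. Take the $(F,\emptyset)$ entry, and let $u^{(a)}(F)$ be the coefficient of $\eps^a$ in the sum over all $m\ge0$. A sequence of transitions that contributes to it starts and ends at level $0$ and uses $R_1,R_2$ at most $a$ times. By Lemma~\ref{lem:matrix} it uses $R_0$ at most $21a$ times, so $m\le22a$. Thus $u^{(a)}(F)$ is a finite sum of iterated integrals of bounded analytic functions, which gives analyticity and (i).

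For $\theta=1/n$, the last integral is at most $2(\eta s)^N$ by \eqref{eq:R} and Theorem~\ref{thm:est}. Taking $N=61A$ gives (ii). For (iii), fix $n$ and observe that an integral with $m$ factors $R$ is $O(t^m)$ as $t\to0$.
\end{proof}

By (iii) and analyticity we may compare powers of $\eps$ in \eqref{eq:hier}. The resulting equations are solved by the $u^{(a)}$, and they determine the Taylor coefficients at $t=0$ recursively, so their analytic solution is unique.

\subsection{The mean ($\E X$)}

Let $\cC$ be the class of graphs in which any two non-adjacent vertices have at most two common neighbors. It is closed under $F\mapsto F^f$. For $F\in\cC$ let $P(F)$ count the induced paths with two edges, and let $D(F)$ count the non-adjacent pairs with two common neighbors.

A non-adjacent pair with $c\in\{1,2\}$ common neighbors contributes $c(1-t)^{c-1}$ to $\cS_11$. Hence $\cS_11=P-2tD$ on $\cC$. Passing from $F$ to $F^{ab}$ increases $e$ by $2$, $\tau$ by $1$, $P$ by $\deg a+\deg b-2$, and $D$ by the number of triangles on $ab$. Since $\sum_a\binom{\deg a}2=P+3\tau$, we get
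\[ \cL e=2e,\qquad \cL\tau=e,\qquad \cL P=2P+6\tau,\qquad \cL D=3\tau\,. \]
On $\cC$, the equation $r\partial_ru^{(1)}=-\cL u^{(1)}-r\cS_11$ therefore has the solution
\begin{equation}\label{eq:first}
u^{(1)}=\alpha e+\beta P+\gamma D+\zeta\tau\,,
\end{equation}
where the four coefficients are functions of $r$ that vanish at $r=\sqrt\theta$ and satisfy
\[ r\beta'=-2\beta-r,\qquad r\gamma'=r(r^2-\theta),\qquad r\zeta'=-6\beta-3\gamma,\qquad r\alpha'=-2\alpha-\zeta\,. \]
With $\theta$ replaced by $0$, these equations are solved by
\begin{equation}\label{eq:sol}
\beta=-\frac r3,\qquad \gamma=\frac{r^3}3,\qquad \zeta=2r-\frac{r^3}3,\qquad \alpha=-\frac{2r}3+\frac{r^3}{15}\,.
\end{equation}
The differences between the true coefficients and \eqref{eq:sol} are initially $O(\sqrt\theta)$. In the variable $s$ they obey a triangular linear system with non-positive diagonal and forcing $O(\theta)$. So for $\theta=1/n$, the formulas \eqref{eq:sol} are correct up to $\tO(\eps)$. At $t=1$ we have $r=\sqrt2+O(1/n)$ and $\alpha=-8\sqrt2/15+\tO(\eps)$, whence
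\[ \E X=\binom n2\frac\eps r\big(1+\eps\alpha+\tO(\eps^2)\big)=\frac{n^{3/2}}{2\sqrt2}-\frac{4n}{15}+\tO(n^{1/2})\,. \]

\subsection{The variance ($\Var X$)}

Let $\Psi(F_1,F_2)=u(F_1\sqcup F_2)-u(F_1)u(F_2)$, and let $\cA_i$ and $\cL_i$ denote $\cA$ and $\cL$ acting on the $i$-th argument. Only $\cS_2$ couples the two parts of a disjoint union, so
\[ \partial_s\Psi=(\cA_1+\cA_2)\Psi-\eps^2\big(\cI(F_1,F_2)+\cI(F_2,F_1)\big)\,, \]
where
\[ \cI(F_1,F_2)=\sum_{f\in E(F_1)}\ \sum_{w\in V(F_2)}\Big[u\big((F_1\sqcup F_2)\cup(f+w)\big)-u\big(F_1^f\sqcup F_2\big)\Big]\,. \]
Expand in powers of $\eps$. Since $\cI^{(0)}=0$ and $\Psi$ vanishes at $t=0$, we have $\Psi^{(a)}=0$ for $a\le2$. In particular, for $\theta=1/n$,
\begin{equation}\label{eq:Psi}
\Psi(F_1,F_2)=\tO(\eps^3)\,.
\end{equation}

Now let $F_1,F_2\in\cC$. The two graphs in a summand of $\cI$ lie in $\cC$ and have the same $e$, $\tau$ and $D$, while the first has $2\deg w$ more induced paths. By \eqref{eq:first}, $\cI^{(1)}(F_1,F_2)=4\beta e(F_1)e(F_2)$. Thus
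\[ r\partial_r\Psi^{(3)}=-(\cL_1+\cL_2)\Psi^{(3)}-8\beta e(F_1)e(F_2)\,. \]
It follows that $\Psi^{(3)}=\chi\,e(F_1)e(F_2)$, where $r\chi'=-4\chi-8\beta$. As before, $\chi=8r/15+\tO(\eps)$ for $\theta=1/n$.

Let $P_3$ be the path with two edges. By \eqref{eq:first}, $u(P_3)-u(K_2)^2=\eps\beta+\tO(\eps^2)$. Summing covariances over equal, adjacent and disjoint ordered pairs of edges at $t=1$ gives
\begin{align*}
\Var X&=\binom n2pu(K_2)\big(1-pu(K_2)\big)+(n)_3\,p^2\big(u(P_3)-u(K_2)^2\big)+\frac{(n)_4}4\,p^2\,\Psi(K_2,K_2)\\
&=n^{3/2}\Big(\frac1{2r}+\frac\beta{r^2}+\frac\chi{4r^2}\Big)+\tO(n)
=\frac{n^{3/2}}{\sqrt2}\Big(\frac12-\frac13+\frac2{15}\Big)+\tO(n)\,.
\end{align*}
The main term is $\sigma_n^2$, which proves part (a).

\subsection{Higher cumulants ($\kappa_k$)}

Fix $k$ and let $\kappa_k(t)$ be the $k$-th cumulant of $e(G_t)$. By \eqref{eq:u}, it is a fixed polynomial in $n=\eps^{-2}$, $p=\eps/r$, $t$ and finitely many values $u(F)$. Substituting the formal series $\sum_a\eps^au^{(a)}$ produces a Laurent series $\sum_a\eps^a\kappa_k^{(a)}(t,\theta)$ whose coefficients are analytic in $t$. We claim that
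\begin{equation}\label{eq:vanish}
\kappa_k^{(a)}\equiv0\qquad\text{for }a<-3\,.
\end{equation}
By Lemma~\ref{lem:exp}(iii), $[t^j]\kappa_k$ equals the Laurent polynomial $\sum_a\eps^a[t^j]\kappa_k^{(a)}$. So it suffices to show that $[t^j]\kappa_k=O(n^{3/2})$ as $n\to\infty$ with $\theta$ and $j$ fixed.

Let each edge $f$ be present initially with its own probability $\lambda_f$. By \eqref{eq:raw}, $[t^j]\kappa_k$ is a polynomial in the $\lambda_f$ of degree at most $k+2j$. Consider a monomial whose variables are the edges of a graph $G$ without isolated vertices. Its coefficient can be computed with $\lambda_f=0$ outside $G$, so it does not depend on $n$. Suppose that $E(G)$ splits into two non-empty classes with no triangle of $G$ meeting both. Then the classes evolve independently, their cumulants add, and the coefficient is zero. Otherwise $G$ can be built from one edge by repeatedly adding a triangle that contains an existing edge, and so $e(G)\ge2v(G)-3$. Hence there are $O(n^{(i+3)/2})$ non-zero monomials of degree $i$, all with bounded coefficients. Setting $\lambda_f=(n\theta)^{-1/2}$ proves \eqref{eq:vanish}.

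Now take $\theta=1/n$ and $t=1$. Parts (i) and (ii) of Lemma~\ref{lem:exp}, together with \eqref{eq:vanish}, give
\[ \kappa_k(1)=\tO(n^{3/2})\,. \]
So every cumulant of order $k\ge3$ of $(X-\mu_n)/\sigma_n$ tends to $0$. By part (a), the first two tend to $0$ and $1$. Part (b) follows by the method of moments.

\subsection{Point probabilities ($\Pr(X=m)$)}

Take $\theta=1/n$ and $t=9/10$. Let $F_0$ be a triangle with a further triangle attached, through a new vertex, to each of two of its edges. It has $5$ vertices and $7$ edges. Call a copy of $F_0$ in $G_t$ \emph{isolated} if its edges lie in no triangles of $G_t$ other than its own three, and let $Z$ count such copies. Writing $N(F)$ for the number of embeddings of $F$ in $G_t$, we have
\[ |\mathrm{Aut}(F_0)|\,Z\ge N(F_0)-\sum_{f\in E(F_0)}N(F_0^f)-\sum_{f\in\binom{V(F_0)}2\setminus E(F_0)}N(F_0\cup f)\,. \]
By \eqref{eq:u} and Lemma~\ref{lem:exp},
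\[ \E N(F_0)=\Theta(n^{3/2}),\qquad \E N(F_0^f)=\big(\tfrac1{18}+o(1)\big)\E N(F_0),\qquad \E N(F_0\cup f)=O(n)\,. \]
For each graph $F$ here, $v(F)-e(F)/2\le3/2$, and every subgraph with at least one vertex has $v-e/2\ge1$. Pairs of embeddings that share a vertex therefore contribute $O(n^2)$ to $\E N(F)^2$. By \eqref{eq:Psi}, disjoint pairs contribute at most $(\E N(F))^2+\tO(n^{3/2})$. So $\Var N(F)=O(n^2)$. Since $7/18<1$, Chebyshev's inequality gives $\Pr(Z<cn^{3/2})=O(1/n)$ for some constant $c>0$.

Given $G_t$, the isolated copies evolve independently of each other and of the rest of the graph. Each yields two triangles of the packing with probability $2/3$, and one otherwise. So, given $G_t$, the variable $M$ is the sum of a $\mathrm{Bin}(Z,2/3)$ variable and an independent variable. Consecutive point probabilities of this binomial differ by $O(1/Z)$. Consequently $h(m)=\Pr(X=m,\,Z\ge cn^{3/2})$ satisfies
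\[ |h(m+3)-h(m)|=O(n^{-3/2}),\qquad \sum_m|\Pr(X=m)-h(m)|=O(1/n)\,. \]
Fix $\xi>0$ and average $h$ over $m,m+3,\dots,m+3\lfloor\xi\sigma_n\rfloor$, where $m\equiv\binom n2\pmod3$. By part (b),
\[ \sigma_n\Pr(X=m)=3\varphi\big((m-\mu_n)/\sigma_n\big)+O(\xi)+o(1) \]
uniformly in $m$. Letting $\xi\to0$ proves part (c). \qed

\section{Proof of Theorem~\ref{thm:est}}\label{sec:proof}

From now on the process starts from $K_n$. Set
\[ \rho=(\log n)^{1/5},\qquad \delta=e^{-\rho^2},\qquad d=\delta^{-10},\qquad L=\lceil\rho^2\rceil\,, \]
and let $K$ satisfy $\exp(\rho^4)\le K\le\exp(\rho^{9/2})$. Note that $K$ and $(2d)^{L+1}$ are $n^{o(1)}$.

We advance in time intervals $[s_0,s_1]$, writing $t_0$ for the value of $t$ at $s_0$. An interval is \emph{long} if $s_1-s_0\le\rho$ and $t_0\le1/(4d)$, and \emph{short} if $s_1-s_0\le1/\rho$.

For $H\subset E(F)$, let $F^H$ be $F$ with one new vertex attached to the ends of each edge of $H$. If $J$ is the set of these new vertices, then $(F^H,J)$ is a state, and we write
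\[ \Delta_Hg(F)=\nabla_Jg(F^H)=\sum_{I\subset H}(-1)^{|H\setminus I|}g(F^I)\,. \]
Say that $F$ is \emph{$x$-sparse} if every vertex set $Z$ spans at most $2|Z|+x$ edges, and there is a set of at most $x$ vertices outside which any two non-adjacent vertices have at most two common neighbors. Every $F$ is $|F|$-sparse. The property is preserved by deleting vertices and by $F\mapsto F^f$. If $F$ is $x$-sparse and $T$ is a triangle on $V(F)$, then $F\cup T$ is $(x+3)$-sparse.

The two halves of the argument are the following.

\begin{proposition}\label{prop:weak}
Let $[s_0,s_1]$ be long, and suppose that $\|U(s_0)\|_K\le2$. Then for every $x$-sparse $F$ with $|F|\le K/\log n$ and every $H\subset E(F)$, throughout the interval
\[ |\Delta_Hu(F)|\le4^{|F^H|}\,\delta^{|H|}\,d^{24x}\,. \]
\end{proposition}

\begin{proposition}\label{prop:strong}
Let $[s_0,s_1]$ be long or short, and suppose that $\|U(s_0)\|_K\le2$. Then for all $s\in[s_0,s_1]$,
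\[ \|U(s)\|_{K/\log^3n}\le e^{\eta(s-s_0)}\|U(s_0)\|_K+1/n\,. \]
\end{proposition}

To deduce Theorem~\ref{thm:est}, start at $s=0$ with $K=\exp(\rho^{9/2})$, where the norm is $1$. Use long intervals of length $\rho$ until $t>1/(4d)$; there are $O(\rho^4)$ of them. The remaining range of $s$ has length at most $\frac12\log(4d)=O(\rho^2)$, and we cover it by $O(\rho^3)$ short intervals. Apply Proposition~\ref{prop:strong} to each interval in turn. The norm stays below $e^{\eta\log n}(1+O(\rho^4/n))<2$, and $K$ stays above $\exp(\rho^{9/2}-O(\rho^4\log\log n))\ge\exp(\rho^4)$, as required.

\subsection{From weak estimates to strong ones ($\nabla_Ju$)}

We prove Proposition~\ref{prop:strong}, assuming Proposition~\ref{prop:weak}. Put $\bar\delta=\delta$ if the interval is long and $\bar\delta=1$ otherwise. For $x$-sparse $F$ with $|F^H|\le K/\log n$ we have, throughout the interval,
\begin{equation}\label{eq:weak}
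|\Delta_Hu(F)|\le4^{|F^H|}\,\bar\delta^{|H|}\,d^{24x}\,.
\end{equation}
For a long interval this is Proposition~\ref{prop:weak}. For a short one it holds because the monotonicity of $p^{e(F')}u(F')$ gives $0\le u(F')\le2e^{e(F')/\rho}$ whenever $|F'|\le K$.

Write $\cB=-\Pi+R$. Let $V$ solve $\partial_sV=\cB V$ on the finite set of states with $|F|\le K$, with the transitions that leave this set discarded and with $V(s_0)=U(s_0)$. Since $\Pi\ge0$, Duhamel's formula, \eqref{eq:R} and Gronwall's inequality give
\[ \|V(s)\|_K\le e^{\eta(s-s_0)}\|U(s_0)\|_K\le3\,. \]
Set $K'=K/\log^3n$, $j=\lfloor K/(4\log n)\rfloor$ and $h=s-s_0$, and fix a state $(F,J)$ with $|F|\le K'$. In $j$ transitions it reaches only graphs of size at most $K'+3j\le K/\log n$. Hence in this coordinate
\begin{equation}\label{eq:dyson}
(U-V)(s)=\int_{s>\sigma_1>\dots>\sigma_j>s_0}\cB(\sigma_1)\cdots\cB(\sigma_j)\,(U-V)(\sigma_j)\,.
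\end{equation}

We bound the contributions of $U$ and $V$ separately, by the same counting argument. Suppose that a term is expanded $j$ times, and that every term has a positive weight and a counter, with initial counter $\nu$. In one expansion of a term with counter $\nu'$, measure each new term by the absolute value of its coefficient times the ratio of its weight to the old weight. Suppose that the new terms are of two kinds: the first do not raise the counter and have total measure at most $a\nu'$, and the second raise it by at most one and have total measure at most $b$. Classify the final terms by the number $m$ of expansions of the second kind. Their total measure, multiplied by the volume $h^j/j!$ of the simplex, is at most
\begin{equation}\label{eq:count}
\begin{split}
\frac{h^j}{j!}\sum_{m=0}^j\binom jmb^m\big(a(\nu+m)\big)^{j-m}
&\le2^{-j}\sum_{m\ge0}\frac{(2hb)^m}{m!}\,e^{2ha(\nu+m)}\\
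&=2^{-j}\exp\big(2ha\nu+2hb\,e^{2ha}\big)\,.
\end{split}
\end{equation}

For $V$, use the weight $\Lambda^{-\ell}$ and the counter $|J|$, with $a=1$ and $b=\eta$. Since $h\le\rho$ and $\nu\le K'$, the contribution of $V$ to \eqref{eq:dyson} is at most $\Lambda^{-\ell(F,J)}2^{-j+o(j)}$.

For $U$, Lemma~\ref{lem:matrix} shows that the integrand equals $\nabla_J[\cA(\sigma_1)\cdots\cA(\sigma_j)u](F)$, with $u$ evaluated at time $\sigma_j$. This is a signed sum of at most $2^{K'}$ values at $K'$-sparse graphs of size at most $K'$. We expand each value in terms of the form $\Delta_Hg(F')$, starting with $H=\emptyset$ and $x=K'$. The counter is $|H|$ and the weight is the right side of \eqref{eq:weak}. Directly from the definitions,
\[ \Delta_H\cL g(F')=\sum_{f\in E(F')\setminus H}\Delta_{H\cup\{f\}}g(F')+\sum_{f\in H}\Big[\Delta_Hg(F'^f)-\Delta_Hg(F')+\sum_{f'}\Delta_{(H\setminus\{f\})\cup\{f'\}}g(F'^f)\Big]\,, \]
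where $f'$ ranges over the two new edges of $F'^f$. The bracketed terms keep the counter and have total measure at most $256|H|$. The first sum raises the counter by one and has total measure at most $64\bar\delta K/\log n$.

By Lemma~\ref{lem:matrix}(iii), the operators $\cS_1,\cS_2$ also produce terms of this form. In each of them $|H|$ does not increase and drops by at most $7$, and $x$ increases by at most $3$. Their total measure is $O(K^3\eps\,\delta^{-7}d^{72})\le1$. So \eqref{eq:count} applies with $\nu=0$, $a=256$ and $b=64\bar\delta K/\log n+1$.

On a long interval, $2hb\,e^{2ha}\le e^{O(\rho)}(\delta j+1)=o(j)$. On a short interval, $2hb\,e^{2ha}=O(j/\rho)=o(j)$. The initial weights sum to at most $(8d^{24})^{K'}=e^{o(j)}$, so the contribution of $U$ to \eqref{eq:dyson} is at most $2^{-j+o(j)}$. Finally, $\Lambda^{\ell(F,J)}\le\Lambda^{3K'}=e^{o(j)}$. Thus $\|U(s)-V(s)\|_{K'}\le2^{-j+o(j)}\le1/n$, proving Proposition~\ref{prop:strong}. \qed

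\subsection{Marked triangles ($F^*$)}

The rest of the paper proves Proposition~\ref{prop:weak}. Fix $F\subset K_n$, $H$ and $x$ as in its statement, and a time $t$ in the interval. We may assume that $F$ has an edge. Put
\[ p_0=p(t_0),\qquad \pi=\frac d{np_0^2}=d\Big(2t_0+\frac1n\Big)\,. \]
Then $t<t_0+\pi<1$ and $p_0\pi\le n^{-1/2+o(1)}$. A triangle is \emph{marked} if it lies in $G_{t_0}$, is not a triangle of $F$, and has label at most $t_0+\pi$. We work with the finite measure
\[ \Q(\,\cdot\,)=\frac{\Pr(\,\cdot\,\cap\{F\subset G_{t_0}\})}{p_0^{e(F)}(1-t_0)^{\tau(F)}}\,, \]
whose total mass is $u_{t_0}(F)\le2$, and write $\Q[\,\cdot\,]$ for integration against it.

Let $F\subset F'\subset K_n$ with $|F'|\le K$, and let $\cT$ be a set of triangles of $F'$ that are not in $F$. Then
\begin{equation}\label{eq:cost}
\Q(F'\subset G_{t_0},\ \cT\text{ is marked})=p_0^{e(F')-e(F)}\pi^{|\cT|}\,(1-t_0)^{\tau(F')-\tau(F)-|\cT|}\,u_{t_0}(F')\,.
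\end{equation}
This is at most twice the \emph{cost} $p_0^{e(F')-e(F)}\pi^{|\cT|}$. Attaching a marked triangle with a new vertex to a given edge costs at most $d$ in total over the choice of that vertex. A marked triangle on given vertices that brings at least one new edge costs at most $p_0\pi$. Every use of \eqref{eq:cost} below has $|F'|=O(L|F|)\le K$.

We explore the marked triangles around $F$. The edges of $F$ are \emph{roots} and have depth $0$. Examine the edges of depth less than $L$ one at a time, in breadth-first order. When $f$ is examined, take every vertex $w$ not yet in the graph for which $f+w$ is marked, and add $w$ and the two other edges of $f+w$. These edges have depth one more than $f$. The triangle $f+w$ is a \emph{child} of $f$ and the \emph{parent} of its two new edges. The resulting graph $F^*$ is $x$-sparse, and consists of $F$ with a tree of triangles hanging from each root.

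A marked triangle is \emph{stray} if it contains an edge of depth less than $L$ but belongs to none of the trees. Its vertices all lie in $F^*$, and one or two of its edges do not. Let $Z$ be the set of vertices of stray triangles. We classify the roots as follows.
\begin{itemize}
\item A root is \emph{tangled} if $Z$ contains both its ends or a vertex added in its tree.
\item A root is \emph{irregular} if it is not tangled, but some edge of depth less than $L$ in its tree has a number of children that differs from $d$ by more than $2d^{0.7}$.
\item Tangled and irregular roots are \emph{bad}, and the others are \emph{good}.
\end{itemize}
In the tree of an untangled root, the only marked triangles on an edge of depth less than $L$ are its children and its parent, if it has one.

\subsection{Bad roots ($B$)}

\begin{lemma}\label{lem:bad}
If $B$ is a non-empty set of roots with $|B|\ge12x$, then $\Q(\text{all roots in $B$ are bad})\le d^{-10|B|}$.
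\end{lemma}

\begin{proof}
Suppose first that at least $|B|/2$ roots are tangled. Let $E'$ be the set of edges of stray triangles that are not in $F^*$. Each vertex of $Z$ is an end of an edge in $E'$, or a common neighbor in $F^*$ of the ends of such an edge. By sparsity, $|Z|\le4|E'|+x$, and the number of tangled roots is at most $2|Z|+x\le8|E'|+3x$. Hence $|E'|\ge|B|/32$. We can therefore list $k=\lceil|B|/64\rceil$ stray triangles, each having an edge that lies neither in $F^*$ nor in an earlier one.

Specify their $3k$ vertices in turn. For each, expose the chain of at most $L$ tree triangles that leads to it from the part already exposed, or choose it within that part. Summed over all choices, this costs at most $K(2d)^{L+1}=n^{o(1)}$ per vertex. Each stray triangle then costs at most $p_0\pi$. By \eqref{eq:cost}, this case has measure at most
\[ 2\big(n^{o(1)}p_0\pi\big)^k\le n^{-k/3}\le\tfrac12d^{-10|B|}\,. \]

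Otherwise at least $|B|/2$ roots in $B$ are irregular. Choose an offending edge in each of their trees. By sparsity these edges span at least $|B|/5$ vertices, so some $k=\lceil|B|/10\rceil$ of them, say $f_1,\dots,f_k$, form a forest. Let $F'$ consist of $F$ and the chains of tree triangles leading to the $f_i$. The total cost over all choices of the roots, chains and edges is at most $2^{|B|}(2d)^{Lk}$.

Fix such a choice. Let $\Q'$ be $\Q$ restricted to the event that the chains are marked, divided by their cost. For $w\notin V(F')$ let $\one_{i,w}$ indicate that $f_i+w$ is marked, and set
\[ A_i=\sum_{w\notin V(F')}\big(\one_{i,w}-p_0^2\pi\big)\,. \]
On the event under consideration, $\sum_w\one_{i,w}$ is the number of children of $f_i$, so $|A_i|\ge d^{0.7}$ for all $i$. With $m=40Lk$ and $y=d^{0.6}$, we claim that
\begin{equation}\label{eq:moment}
\Q'\Big[\prod_{i=1}^kA_i^{40L}\Big]\le2y^m\,.
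\end{equation}
Given this, Markov's inequality bounds the measure of the second case by
\[ 2^{|B|}(2d)^{Lk}\cdot2d^{-4Lk}\le\tfrac12d^{-10|B|}\,, \]
and the lemma follows.

To prove \eqref{eq:moment}, expand the product. A term assigns a vertex $w$ to each of the $m$ factors, and so partitions them into blocks with a common vertex. Multiply out every block of size $b\ge2$ into $2^b$ terms. Suppose the block involves $j$ distinct edges $f_i$. Any $j'\ge1$ of these span at least $j'+1$ vertices, so for each of the $2^b$ terms the absolute coefficient times the cost is at most $p_0^{j+1}\pi^j$. After summing over its vertex, the block contributes a factor of at most $2^bd(p_0\pi)^{j-1}$.

Do not multiply out the blocks of size one, and let $J$ be the set of their vertices. Each of these vertices brings two edges and exactly one triangle, which is marked. By the equality in \eqref{eq:cost}, these blocks therefore replace the factor $u_{t_0}(\cdot)$ by $(p_0^2\pi)^{|J|}\nabla_Ju_{t_0}(F'')$, where $(F'',J)$ is a state of level $|J|$. By hypothesis, $|\nabla_Ju_{t_0}(F'')|\le2\Lambda^{-|J|}$. So, apart from one overall factor $2$, each such block contributes at most $d/\Lambda$ after summing over its vertex.

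Divide the contribution of each block of size $b$ by $y^b$. The sum over all blocks containing any given factor is then at most
\[ \frac d{\Lambda y}+d\sum_{b\ge2}\Big(\frac{80L}y\Big)^b+d\sum_{j\ge2}(kp_0\pi)^{j-1}\Big(1+\frac2y\Big)^{40Lj}\le1\,. \]
By induction on the number of factors, the sum over all partitions of the product of these normalized contributions is at most $1$. This proves \eqref{eq:moment}.
\end{proof}

\subsection{Good roots ($N_f$)}\label{sec:good}

The \emph{marked scan} is the continuation from $G_{t_0}$ that uses only marked triangles. Put
\[ z=np_0^2(t-t_0),\qquad q=p/p_0=(1+2z)^{-1/2},\qquad \bar d=q^2(d-z)\,. \]
Since the interval is long, $q\ge e^{-\rho}$, $z\le e^{2\rho}$ and $\bar d\ge\delta^{-9}$. Condition on $G_{t_0}$ and on the set of marked triangles. After the change of variable from $t$ to $z$, their labels $z_T$ are independent and uniform on $(0,d]$. For a good root $f$, let $N_f$ count its children that are intact at time $z$ in the marked scan.

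\begin{lemma}\label{lem:good}
Under this conditioning, for every good root $f$ there are non-negative random variables $\xi_f,\xi_f'$, depending only on the labels in its tree, such that $\E\xi_f\le2$ and $\E\xi_f'\le\delta$, and such that whenever $f$ is present at time $z$ in the marked scan,
\[ q^{-1}\le\xi_f\qquad\text{and}\qquad q^{-1}|N_f/\bar d-1|\le\xi'_f\,. \]
\end{lemma}

\begin{proof}
For the edges $e$ of the tree, define times $Y_e^-$ and $Y_e^+$ recursively. At depth $L$ let $Y_e^-=0$ and $Y_e^+=\infty$. At smaller depths let
\[ Y_e^\pm=\min\big\{z_T:\ T=\{e,a,b\}\text{ is a child of }e,\ \ Y_a^\mp>z_T,\ Y_b^\mp>z_T\big\}\,, \]
with $\min\emptyset=\infty$. By induction from depth $L$ upwards, the marked scan has two properties:
\begin{enumerate}
\item[(1)] if $Y_e^+<\infty$, then $e$ is deleted no later than $Y_e^+$;
\item[(2)] if $e$ is deleted by a triangle other than its parent, then this happens no earlier than $Y_e^-$.
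\end{enumerate}
For (1), if $T$ attains the minimum, then $a$ and $b$ are present when $T$ is scanned, by (2). For (2), the deleting triangle is a child $T$ of $e$ whose edges $a,b$ are present when it is scanned. By (1) and the distinctness of labels, $Y_a^+,Y_b^+>z_T$.

Let $g_e^\pm(z)=\Pr(Y_e^\pm>z)$. Disjoint subtrees have independent labels, so at depths less than $L$
\[ g_e^\pm(z)=\prod_{T=\{e,a,b\}}\Big(1-\frac1d\int_0^zg_a^\mp g_b^\mp\Big)\,, \]
where the product is over the children of $e$. Use the variable $\varsigma=-\log q\in[0,\rho]$, for which $d\varsigma=q^2\,dz$, and put $\psi=(g_e^\pm/q)^2$. Then $\psi(0)=1$ and $d\psi/d\varsigma=-2\omega\psi$, where
\[ \omega=\frac1d\sum_{T=\{e,a,b\}}\frac{g_a^\mp g_b^\mp/q^2}{1-\frac1d\int_0^zg_a^\mp g_b^\mp}-1\ \ge-1\,. \]
The lower bound on $\omega$ gives
\[ |\psi(\varsigma)-1|\le2\int_0^\varsigma e^{2(\varsigma-\varsigma')}|\omega(\varsigma')|\,d\varsigma'\,. \]

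Let $E_i(\varsigma)$ be the maximum of $e^{-2\varsigma}|\psi-1|$ over both signs and all edges of depth $L-i$. Then $E_0\le1$. An edge of depth $L-i-1$ has $(1\pm2\delta^3)d$ children, and $z/d\le\delta^9$. For such an edge, therefore, $|\omega|\le2e^{2\varsigma}E_i+3\delta^3$. It follows that
\[ E_{i+1}(\varsigma)\le3\delta^3+4\int_0^\varsigma E_i,\qquad\text{and so}\qquad E_i(\varsigma)\le\frac{(4\varsigma)^i}{i!}+3\delta^3e^{4\varsigma}\,. \]
For $i\ge L-1$ the first term is at most $\delta^3$. Thus $|g_e^\pm/q-1|\le\delta^2$ at depths $0$ and $1$.

By (1) we may take $\xi_f=q^{-1}\one_{\{Y_f^+>z\}}$. Let $N^\pm$ count the children $T=\{f,a,b\}$ with $z_T>z$ and $Y_a^\pm,Y_b^\pm>z$. If $f$ is present at time $z$, then (1) and (2) give $N^-\le N_f\le N^+$. Each of $N^\pm$ is a sum of independent indicators and has mean $(1+O(\delta^2))\bar d$. Hence $\E|N^\pm/\bar d-1|=O(\delta^2+\bar d^{-1/2})=O(\delta^2)$. Since $q^{-1}\le e^\rho$, we may take $\xi_f'=q^{-1}\big(|N^-/\bar d-1|+|N^+/\bar d-1|\big)$.
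\end{proof}

\subsection{The weak estimate ($\Delta_Hu$)}

For $I\subset H$, let $\bar N_I$ count the injections $f\mapsto w_f$ from $I$ to $[n]\setminus V(F)$ for which all the triangles $f+w_f$ are marked. Let $N_I$ count those for which these triangles are also intact at time $t$ in the marked scan, and let $\one_F$ indicate that $F$ is intact then.

Given $G_{t_0}\supset F$, the labels of the triangles of $F$ are independent of the marked scan. When they all exceed $t$, the marked scan agrees with the true process up to time $t$. Moreover, a triangle of $G_t$ has label at most $t_0+\pi$ with conditional probability $(t_0+\pi-t)/(1-t)$, and $np^2(t_0+\pi-t)=\bar d$. So \eqref{eq:u} gives
\begin{equation}\label{eq:tilde}
\tilde u(I):=q^{-e(F)}\,\bar d^{-|I|}\,\Q[\one_FN_I]=\frac{(n-v(F))_{|I|}}{n^{|I|}}\,u_t(F^I)\,.
\end{equation}
We first bound $\hat u(H)=\sum_{I\subset H}(-1)^{|H\setminus I|}\tilde u(I)$.

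Let $B$ be the set of bad roots. If $f$ is a good root and $f+w$ is a child of $f$, then $w$ forms no marked triangle with another root, since that triangle would be stray. Hence $N_I=N_{I\cap B}\prod_{f\in I\setminus B}N_f$, and
\[ \hat u(H)=q^{-e(F)}\,\Q\bigg[\one_F\prod_{f\in H\setminus B}\Big(\frac{N_f}{\bar d}-1\Big)\sum_{I\subset H\cap B}(-1)^{|(H\cap B)\setminus I|}\frac{N_I}{\bar d^{|I|}}\bigg]\,. \]
Take absolute values, bound $N_I/\bar d^{|I|}$ by $\bar N_I$, and apply Lemma~\ref{lem:good}. The trees of distinct good roots have independent labels, so
\begin{equation}\label{eq:hat}
|\hat u(H)|\le2^{e(F)}\delta^{|H|}\sum_{B\subset E(F)}\Big(\frac{e^\rho}\delta\Big)^{|B|}\sum_{I\subset H\cap B}\Q\big[\one_{\{\text{all roots in $B$ are bad}\}}\bar N_I\big]\,.
\end{equation}

We have $\Q[\bar N_I^2]\le2\big(d(d+2)\big)^{|I|}$ by \eqref{eq:cost}. Indeed, the first injection costs at most $d^{|I|}$. In the second, each $f\in I$ uses the same vertex as before (cost $1$), a new vertex (cost at most $d$), or a vertex previously assigned to another edge (cost at most $Kp_0\pi\le1$). By the Cauchy--Schwarz inequality, the summand for $B$ in \eqref{eq:hat} is at most
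\[ \sqrt2\,d^{2|B|}\,\Q(\text{all roots in $B$ are bad})^{1/2}\le2d^{24x}\,. \]
Here we used the total mass of $\Q$ when $|B|\le12x$, and Lemma~\ref{lem:bad} otherwise. Therefore
\begin{equation}\label{eq:hatbound}
|\hat u(H)|\le2\cdot4^{e(F)}\delta^{|H|}d^{24x}\,,
\end{equation}
and the same bound holds with any subset of $H$ in place of $H$.

It remains to remove the falling factorial from \eqref{eq:tilde}. We have $u_t(F^I)=\Phi(|I|)\,\tilde u(I)$, where
\[ \Phi(k)=n^k\,\frac{\Gamma(n-v(F)-k+1)}{\Gamma(n-v(F)+1)}\,. \]
On the complex disc $|k|\le n^{1/3}$, the logarithmic derivative of $\Phi$ is $O(n^{-2/3})$, so $|\Phi|\le2$ there. By Cauchy's estimate, the $i$-th forward difference of $\Phi$ satisfies
\[ |\Delta^i\Phi(k)|\le2\,i!\,(n^{1/3}/2)^{-i}\le2\delta^i\qquad\text{for }0\le i,k\le K\,. \]
Since $\tilde u(I)=\sum_{I'\subset I}\hat u(I')$, the bound \eqref{eq:hatbound} now gives
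\[ |\Delta_Hu_t(F)|=\bigg|\sum_{I\subset H}\hat u(I)\,\Delta^{|H\setminus I|}\Phi(|I|)\bigg|\le4\cdot2^{|H|}\,4^{e(F)}\delta^{|H|}d^{24x}\le4^{|F^H|}\delta^{|H|}d^{24x}\,. \]
This proves Proposition~\ref{prop:weak}, and with it Theorem~\ref{thm:est}. \qed

\end{document}
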